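# Equivalence of ensembles for the Toda lattice from the thermodynamic limit of finite-gap tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** The uniform measure on the isospectral torus of a finite-gap set is shown to have a thermodynamic limit whenever the density of states converges with bounded fourth moment and the capacity converges to a positive number. Nothing is assumed about the positions or widths of the individual bands. The limit depends only on the two limiting quantities, and it is described by a determinant formula, the dressing equation of the thermodynamic Bethe ansatz and independent coin tosses. It follows that a generalized Gibbs ensemble of the Toda lattice is the local limit of *every* sequence of Liouville tori that has its density of states and mean stretch in the limit, subject to the same moment bound. We also identify the large-volume limit of the infinite-time averages for stationary ergodic initial data with absolutely continuous marginals.

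**Contents.** 1. Introduction. 2. Preliminaries. 3. Averages over a single torus. 4. The thermodynamic limit. 5. Equivalence of ensembles and relaxation. 6. Discussion.

## 1. Introduction

The statistical mechanics of an integrable many-body system rests on a hypothesis about its invariant tori. A trajectory never leaves its Liouville torus, so the uniform measure on one torus takes the place of the microcanonical ensemble. A torus of $N$ particles is labelled by $N+1$ numbers, but local observables are expected to feel only a coarse summary of these. Their statistics should then be those of a generalized Gibbs ensemble. This equivalence of ensembles is one of the working assumptions of generalized hydrodynamics [17].

The standard classical example is the Toda lattice, which we now recall. In the Flaschka variables $a_n=e^{(q_n-q_{n+1})/2}$, $b_n=p_n$ it reads

$$\dot a_n=\tfrac12a_n(b_n-b_{n+1}),\qquad \dot b_n=a_{n-1}^2-a_n^2. \tag{1.1}$$

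The flow preserves the spectrum of the Jacobi matrix

$$(Ju)_n=a_nu_{n+1}+b_nu_n+a_{n-1}u_{n-1},\qquad n\in\mathbb Z. \tag{1.2}$$

For $N$-periodic data this spectrum is a finite union $E$ of intervals, and it labels the Liouville torus. The coarse summary consists of the density of states $\rho_E$ and the number $A_E=(a_1\cdots a_N)^{1/N}$, so that $-2\log A_E$ is the mean stretch. The generalized Gibbs ensembles are the probability measures

$$\mathbf P_N\propto\exp\Big(-\sum_{n=1}^NV(J)_{nn}\Big)\prod_{n=1}^Na_n^{2P-1}\,da_n\,db_n \tag{1.3}$$

on $N$-periodic data. Here $P>0$, and $V$ is a real polynomial of even degree at least two with positive leading coefficient. Quadratic $V$ gives thermal equilibrium.

The measures (1.3) are well understood. Spohn [16] computed their free energy and density of states, Guionnet and Memin [9] proved large deviation principles, and Mazzuca and Memin [12] proved central limit theorems. Aggarwal [1] established the quasiparticle picture in thermal equilibrium. These results concern tori that are typical for $\mathbf P_N$. They give no information on a prescribed torus, for instance one whose bands are placed at the quantiles of a given distribution.

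The same question arises in the theory of soliton gases. El and his collaborators [5, 6] define such a gas as the limit of finite-gap solutions with uniformly distributed phases, as the number of gaps grows. The resulting integral equations have been analysed rigorously [11], and so has the convergence of averaged densities and fluxes for regularly distributed bands [19]. These results were obtained for continuous wave equations. To our knowledge, neither there nor for the Toda lattice has the random field itself been shown to converge.

The main result of this paper answers both questions for the Toda lattice. We prove that the uniform measure on the torus of an arbitrary finite-gap set $E$ converges as soon as $\rho_E$ and $A_E$ do, under a fourth moment bound, and we determine the limit.

The proof examines the lattice from one site, through the diagonal Green function. Averages of its ratios are determinants of a single kernel. This is the analogue of the ratio formulas of random matrix theory [2, 8], applied to the averaging in separated variables of [7, 15]. The kernel solves a potential problem on $E$. After a symmetrization familiar from vortex dynamics [20], that problem passes to the limit whatever the fine structure of $E$ may be. The outcome resembles the homogenization of Dirichlet problems in perforated domains [3], where the convergence of one solution controls all the others [4]. The Green function does not distinguish the two halves of the lattice, and we recover this information from an estimate of Minami type [13].

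The text is arranged as follows. Section 2 collects the facts on Jacobi matrices and finite-gap tori that we take from the literature. Section 3 derives exact identities on one torus, and Section 4 passes to the limit. Section 5 contains the applications to the periodic lattice. The main results are Theorem 1 of Section 4 and Theorems 2 and 3 of Section 5. Section 6 comments on their scope.

## 2. Preliminaries

### 2.1. Jacobi matrices seen from one site

We identify $J$ with a point of $\Omega=((0,\infty)\times\mathbb R)^{\mathbb Z}$, equipped with the product topology, and denote the shift by $S$. Convergence of measures always means weak convergence. Let $\Omega_0$ be the set on which $\sum_{n>0}a_n^{-1}=\sum_{n<0}a_n^{-1}=\infty$. By Poincaré recurrence, every shift-invariant probability measure is carried by $\Omega_0$.

Take $J\in\Omega_0$. By Carleman's criterion, $J$ and its restrictions $J_\pm$ to $\pm n\ge1$ are essentially self-adjoint on finitely supported sequences. Let $\sigma$ be the spectral measure of $\delta_0$ for $J$. Let $\nu_+$ be $a_0^2$ times the spectral measure of $\delta_1$ for $J_+$, and let $\nu_-$ be $a_{-1}^2$ times that of $\delta_{-1}$ for $J_-$. Put $\nu=\nu_++\nu_-$ and $s=\nu(\mathbb R)$. Then

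$$F(z):=\Big(\int\frac{\sigma(dx)}{z-x}\Big)^{-1}=z-b_0+\int\frac{\nu(dx)}{x-z}, \tag{2.1}$$

$$\int x\,d\sigma=b_0,\qquad\int x^2d\sigma=b_0^2+s,\qquad s=a_0^2+a_{-1}^2. \tag{2.2}$$

Convergence in $\Omega_0$ implies strong resolvent convergence, so $\sigma$, $\nu_\pm$ and $F$ depend continuously on $J\in\Omega_0$. The triple $(b_0,\nu_+,\nu_-)$ determines $J$ through the recurrence coefficients of orthogonal polynomials. See [18, Ch. 2] for these facts.

For non-real $z,w$ we have

$$|F(w)|\le|w|+|b_0|+\frac{s}{|\operatorname{Im}w|},\qquad\Big|\frac{F(w)}{F(z)}\Big|\le C(z,w), \tag{2.3}$$

with $C(z,w)$ independent of $J$. The second bound holds because $F(\bar z)=\overline{F(z)}$ and, by the Schwarz–Pick lemma, $|F'/F|\le1/\operatorname{Im}z$ in the upper half-plane.

Write $\langle\cdot\rangle$ for the average over a shift-invariant probability measure under which $b_0$ and $s$ are integrable. Define

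$$K(z,w)=\frac1{w-z}\Big\langle\frac{F(w)}{F(z)}\Big\rangle,\qquad\tau_w(dx)=\frac{\langle F(w)\,\sigma(dx)\rangle}{w-x}. \tag{2.4}$$

The first expression for $F$ in (2.1) gives

$$K(z,w)=\frac1{w-z}+\int\frac{\tau_w(dx)}{z-x},\qquad\tau_w(\mathbb R)=1. \tag{2.5}$$

### 2.2. Finite-gap tori

A *finite-gap set* $E$ is a union of $g+1$ disjoint compact intervals of positive length, called bands. Denote its bounded gaps, from left to right, by $\Gamma_1,\dots,\Gamma_g$. Let $R(z)\sim z^{g+1}$ be the square root of $\prod(z-e)$, taken over the endpoints $e$ of the bands, that is analytic off $E$. Let $\rho_E$ be the equilibrium measure of $E$ and $A_E$ its capacity. Thus

$$\int\log|x-y|\,\rho_E(dy)\ge\log A_E\quad(x\in\mathbb R),\qquad\text{with equality on }E. \tag{2.6}$$

The isospectral torus $\mathcal T_E$ consists of the Jacobi matrices with spectrum $E$ that are reflectionless on $E$. We use the following classical facts ([18, Chs. 7–9, 13], [14, Ch. 5]).

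**(F1)** The points of $\mathcal T_E$ are parametrized by Dirichlet data $(\mu_j,\epsilon_j)$, where $\mu_j\in\overline{\Gamma_j}$ and $\epsilon_j=\pm1$. The sign is ignored at the ends of a gap. With $Q(z)=\prod_j(z-\mu_j)$,

$$F=\frac RQ,\qquad\sigma(dx)=\frac{|Q(x)|}{\pi|R(x)|}\mathbf 1_E(x)\,dx,\qquad\nu_+-\nu_-=\sum_j\epsilon_j\,\nu(\{\mu_j\})\,\delta_{\mu_j}, \tag{2.7}$$

and $\nu$ has no atoms other than the $\mu_j$.

**(F2)** The Abel map identifies $\mathcal T_E$ with a $g$-dimensional torus, on which the shift and the flows of the Toda hierarchy act by translations. Under the Haar measure $m_E$ the signs are fair, independent, and independent of $\mu$. The law of $\mu$ is

$$\frac1Z\,\Delta(\mu)\prod_{j=1}^g\frac{d\mu_j}{|R(\mu_j)|},\qquad\Delta(\mu)=\prod_{i<j}(\mu_j-\mu_i). \tag{2.8}$$

**(F3)** Under $m_E$ one has $\langle\sigma\rangle=\rho_E$ and $\langle\log a_0\rangle=\log A_E$.

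**(F4)** If $J$ is $N$-periodic with spectrum $E$, then $\mathcal T_E$ is its Liouville torus, and the Toda hierarchy acts transitively on it. Moreover $\rho_E=\frac1N\sum_{n=1}^N\sigma(S^nJ)$ and $A_E=(a_1\cdots a_N)^{1/N}$.

## 3. Averages over a single torus

In this section $E$ is fixed, averages refer to $m_E$, and we write $\rho=\rho_E$, $A=A_E$. The functions $K$ and $\tau_w$ are then defined for $z,w$ outside the convex hull of $E$.

### 3.1. Averages of ratios are determinants

**Lemma 1.** *For every $l\ge1$ and all $z_i\ne w_j$,*

$$\det\Big[\frac1{w_j-z_i}\Big]_{i,j=1}^l\Big\langle\prod_{i=1}^l\frac{F(w_i)}{F(z_i)}\Big\rangle=\det\big[K(z_i,w_j)\big]_{i,j=1}^l. \tag{3.1}$$

*Moreover $K(z,w)=R(w)k_w(z)/R(z)$, where $k_w(z)-(w-z)^{-1}$ is a polynomial in $z$ and $\int_{\Gamma_j}k_w(x)\,dx/|R(x)|=0$ for each $j$.*

*Proof.* Consider the square matrix whose rows are

$$\Big(1,x,\dots,x^{g-1},\frac1{w_1-x},\dots,\frac1{w_l-x}\Big),\qquad x=\mu_1,\dots,\mu_g,z_1,\dots,z_l.$$

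The functions $(w-x)^{-1}$ and $Q(x)/\big(Q(w)(w-x)\big)$ differ by a polynomial in $x$ of degree less than $g$. Column operations therefore show that the determinant equals

$$\Delta(\mu)\det\Big[\frac1{w_j-z_i}\Big]\prod_{i=1}^l\frac{Q(z_i)}{Q(w_i)}. \tag{3.2}$$

Now integrate each $\mu_j$ over $\Gamma_j$ against $d\mu_j/|R(\mu_j)|$. This replaces evaluation at $\mu_j$ in the $j$th row by the functional $\ell_j(h)=\int_{\Gamma_j}h\,dx/|R|$. Since $\det[\ell_j(x^{i-1})]=Z>0$, we can subtract from $(w-x)^{-1}$ a unique polynomial of degree less than $g$ so that the difference $k_w$ is annihilated by every $\ell_j$. Column operations give the value $Z\det[k_{w_j}(z_i)]$ for the integrated determinant.

Compare this with the integral of (3.2), using (2.8) and $F=R/Q$. For $l=1$ we obtain the formula for $K$, and for general $l$ we obtain (3.1). $\square$

### 3.2. The kernel solves a potential problem

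For non-real $w$ we use the principal logarithm and put

$$p(w)=\int\log(w-x)\,\rho(dx)-\log A. \tag{3.3}$$

**Lemma 2.** *For non-real $w$,*

$$\int\log|x-y|\,\tau_w(dy)=\log(w-x)-p(w),\qquad x\in E. \tag{3.4}$$

*Consequently, for every $\varphi\in C_c^1(\mathbb R)$,*

$$\iint(\varphi(x)-\varphi(y))\log|x-y|\,\rho(dx)\tau_w(dy)=\int\varphi(x)\big(\log(w-x)-p(w)\big)\rho(dx)-\log A\int\varphi\,d\tau_w. \tag{3.5}$$

*Proof.* By (2.7), $\tau_w$ has a density on $E$ that is smooth inside the bands and has at most inverse square root singularities at their ends. Hence

$$u(x)=\int\log|x-y|\,\tau_w(dy)-\log(w-x)$$

is continuous on $\mathbb R$.

Inside a band, (2.5) shows that $u'(x)$ is the mean of the boundary values $K(x\pm i0,w)$. This mean vanishes because $R$ changes sign across the band. In a gap, $u'(x)=K(x,w)$, and its integral over the gap vanishes by Lemma 1. So $u$ is constant on $E$. Integrating $u$ against $\rho$ and using (2.6) and $\tau_w(\mathbb R)=1$, we find that the constant is $-p(w)$. This proves (3.4).

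To get (3.5), integrate (3.4) against $\varphi\,d\rho$, integrate the equality in (2.6) against $\varphi\,d\tau_w$, and subtract. $\square$

**Remark 1.** The identities (2.6) and (3.4) do not separately survive weak limits, because the logarithm is singular on the diagonal. The kernel in (3.5) is continuous. This is the reason why we shall need no information about the individual bands.

### 3.3. The atoms of $\nu$ keep apart

**Lemma 3.** *Let $M_2=\int x^2d\rho$. For every $\delta>0$,*

$$\big\langle(\nu\otimes\nu)\{0<|x-y|\le\delta\}\big\rangle\le16\,M_2^{3/2}\,\delta. \tag{3.6}$$

*Proof.* By (2.5), for large $z$,

$$K(z,w)=-\sum_{j\ge1}\Theta_j(w)z^{-j-1},\qquad\Theta_j(w)=w^j-\int x^jd\tau_w.$$

Comparing the coefficients of $z_1^{-2}z_2^{-3}$ in (3.1) with $l=2$ gives

$$(w_2-w_1)\langle F(w_1)F(w_2)\rangle=\Theta_1(w_1)\Theta_2(w_2)-\Theta_2(w_1)\Theta_1(w_2). \tag{3.7}$$

We next find another expression for $\Theta_1$ and $\Theta_2$. Evaluating $\iint\log|x-y|\,d\tau_w\,d\tau_\zeta$ in two ways by (3.4), we get

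$$\int\log(w-x)\,\tau_\zeta(dx)-p(w)=\int\log(\zeta-x)\,\tau_w(dx)-p(\zeta). \tag{3.8}$$

By (2.1) and (2.4), $\tau_\zeta=\rho+\zeta^{-1}\eta_1+\zeta^{-2}\eta_2+O(\zeta^{-3})$ as $\zeta\to i\infty$, where

$$\eta_1=\langle(x-b_0)\,\sigma(dx)\rangle,\qquad\eta_2=\langle(x^2-b_0x-s)\,\sigma(dx)\rangle.$$

By (2.2) and the Cauchy–Schwarz inequality, these signed measures have total mass zero, and their total variations satisfy $\|\eta_1\|\le M_2^{1/2}$ and $\|\eta_2\|\le2M_2$. Put $H_j(x)=\eta_j((x,\infty))$. Expanding (3.8) in $\zeta^{-1}$ and integrating by parts gives

$$\Theta_j(w)=w^j-\int x^jd\rho+j\int\frac{H_j(x)\,dx}{x-w},\qquad j=1,2. \tag{3.9}$$

Multiply (3.7) by arbitrary monomials in $w_1,w_2$ and integrate over large circles. By (2.1) and (3.9), the two sides of

$$(y-x)\,\langle\nu(dx)\nu(dy)\rangle=2\big(H_1(x)H_2(y)-H_2(x)H_1(y)\big)\,dx\,dy \tag{3.10}$$

have the same moments. Both have compact support, so they are equal.

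Finally, $|H_j|\le\|\eta_j\|$ and $\int|H_j(x+t)-H_j(x)|\,dx\le|t|\,\|\eta_j\|$. It follows that

$$\int|H_1(x)H_2(x+t)-H_2(x)H_1(x+t)|\,dx\le2|t|\,\|\eta_1\|\,\|\eta_2\|.$$

Divide (3.10) by $y-x$ and integrate over $0<|x-y|\le\delta$. The result is at most $8\delta\|\eta_1\|\|\eta_2\|$, which gives (3.6). $\square$

## 4. The thermodynamic limit

Let $E_k$ be any sequence of finite-gap sets such that

$$\rho_{E_k}\to\rho,\qquad A_{E_k}\to A\in(0,\infty),\qquad\sup_k\int x^4\,d\rho_{E_k}<\infty. \tag{4.1}$$

We define $p$ by (3.3) for the limiting pair $(\rho,A)$, and put

$$\gamma(x)=\int\log|x-y|\,\rho(dy)-\log A.$$

By (2.6), the upper semicontinuity of the logarithm and the moment bound, $\gamma\ge0$ on $\mathbb R$. Since $|\log t|=2\log_+t-\log t$, this implies

$$\int\big|\log|x-y|\big|\,\rho(dy)\le C\log(2+|x|). \tag{4.2}$$

Let $\mathcal H$ be the space of functions $f$ with $(1+|x|)f\in L^2(\rho)$. It contains the constants. By (4.2) and $2|f_1f_2|\le|f_1|^2+|f_2|^2$,

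$$\iint\big|\log|x-y|\big|\,|f_1(x)f_2(y)|\,\rho(dx)\rho(dy)<\infty,\qquad f_1,f_2\in\mathcal H. \tag{4.3}$$

### 4.1. Every limit point obeys the dressing equation

**Lemma 4.** *The measures $m_{E_k}$ are tight. Any limit point $m$ is shift-invariant and satisfies $\langle\sigma\rangle=\rho$ and (3.1). For non-real $w$, its measure $\tau_w$ has the form $f_w\rho$, where*

$$f_w\in\mathcal H,\qquad\int f_w\,d\rho=1,\qquad\gamma(x)f_w(x)-\int\log|x-y|\,f_w(y)\,\rho(dy)=p(w)-\log(w-x) \tag{4.4}$$

*for $\rho$-almost every $x$.*

*Proof.* By (2.2) and (F3), the averages of $(b_0^2+s)^2$ under $m_{E_k}$ are bounded by $\int x^4d\rho_{E_k}$. Since $\langle\log a_0\rangle=\log A_{E_k}$ converges, the averages of $|\log a_0|$ are bounded too. Together with shift invariance this gives tightness.

Pass to a subsequence converging to $m$. This measure is shift-invariant, hence carried by $\Omega_0$, where $\sigma$ and $F$ are continuous. Thus $\langle\sigma\rangle=\rho$. The kernel $K$ and the identity (3.1) pass to the limit by the second bound in (2.3).

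By the first bound in (2.3), $F(w)$ is bounded in $L^2(m_{E_k})$ uniformly in $k$. Therefore the measures $\tau_w$ of the tori converge to the measure $\tau_w$ of $m$, and $\int|w-x|\,d|\tau_w|$ stays bounded. The kernel on the left of (3.5) is continuous and grows at most logarithmically. Hence (3.5) holds for $m$, with the limiting $\rho$ and $A$.

For bounded measurable $h$, the Cauchy–Schwarz inequality gives

$$\Big|\int h(x)(w-x)\,\tau_w(dx)\Big|\le\langle|F(w)|^2\rangle^{1/2}\,\|h\|_{L^2(\rho)}.$$

So $\tau_w=f_w\rho$ with $f_w\in\mathcal H$, and its mass is one by (2.5). By (4.3) we may split the left side of (3.5) into

$$\int\varphi(x)\int\log|x-y|\,f_w(y)\,\rho(dy)\,\rho(dx)-\int\varphi\,(\gamma+\log A)f_w\,d\rho.$$

Since $\varphi$ is arbitrary, (4.4) follows. $\square$

### 4.2. The dressing equation has only one solution

We use the positivity of the logarithmic energy, as is done for equations of this kind in [11].

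**Lemma 5.** *The conditions (4.4) determine $f_w$.*

*Proof.* Let $f$ be the real or imaginary part of the difference of two solutions. Then $\int f\,d\rho=0$ and $\gamma f=\int\log|\cdot-y|\,f(y)\,\rho(dy)$. Multiply this equation by $f$ and integrate against $\rho$. Insert

$$\log|t|=\int_0^\infty\big(e^{-r}-e^{-rt^2}\big)\frac{dr}{2r}.$$

The integrand has constant sign for fixed $t$, so (4.3) justifies Fubini's theorem. The term $e^{-r}$ drops out because $f\rho$ has mass zero. We obtain

$$\int\gamma f^2\,d\rho=-\int_0^\infty\frac{dr}{2r}\iint e^{-r(x-y)^2}f(x)f(y)\,\rho(dx)\rho(dy).$$

The left side is non-negative. Gaussian kernels are strictly positive definite on finite signed measures, so the right side is negative unless $f\rho=0$. $\square$

### 4.3. The two halves of the lattice are recovered by coin tossing

**Lemma 6.** *Let $m$ be a limit point of $m_{E_k}$. Under $m$, conditionally on $(b_0,\nu)$, the signed measure $D=\nu_+-\nu_-$ has the law of*

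$$\sum_x\epsilon_x\,\nu(\{x\})\,\delta_x, \tag{4.5}$$

*where $x$ runs over the atoms of $\nu$ and the $\epsilon_x$ are independent fair signs.*

*Proof.* For real $\varphi\in C_c^1(\mathbb R)$ put

$$\Psi(\nu)=\prod_x\cos\big(\varph(x)\,\nu(\{x\})\big).$$

This is the characteristic functional of (4.5) at $\varphi$. It thus suffices to prove

$$\big\langle h(b_0,\nu)\,e^{i\int\varphi\,dD}\big\rangle=\big\langle h(b_0,\nu)\,\Psi(\nu)\big\rangle \tag{4.6}$$

for bounded continuous $h$. By (F1) and (F2), this holds under every $m_{E_k}$, and the left side passes to the limit. The functional $\Psi$ is not continuous, since atoms may merge, so the right side needs an argument.

Partition $\mathbb R$ into half-open intervals $I$ of length $\delta$, with midpoints $x_I$. Choose the partition so that no endpoint is an atom of the finite measure $\langle\nu\rangle$ associated with $m$. The finite product

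$$\Psi_\delta(\nu)=\prod_I\cos\big(\varphi(x_I)\,\nu(I)\big)$$

is then continuous at $m$-almost every $\nu$.

The addition formula gives $|\cos\sum\alpha_j-\prod\cos\alpha_j|\le\sum_{i<j}|\alpha_i\alpha_j|$ for any summable real sequence. Apply it to $t$ times the atoms of $\nu$ in $I$, together with $t$ times the mass of the continuous part of $\nu$ in $I$. Use $|1-\cos\alpha|\le\alpha^2/2$ for this last term. The result is

$$\Big|\cos\big(t\nu(I)\big)-\prod_{x\in I}\cos\big(t\nu(\{x\})\big)\Big|\le\frac{t^2}2\Big(\nu(I)^2-\sum_{x\in I}\nu(\{x\})^2\Big).$$

Consequently

$$|\Psi(\nu)-\Psi_\delta(\nu)|\le\tfrac12\|\varphi\|_\infty^2\,(\nu\otimes\nu)\{0<|x-y|\le\delta\}+\delta\,\|\varphi'\|_\infty\,s. \tag{4.7}$$

By Lemma 3, the average of (4.7) under $m_{E_k}$ is $O(\delta)$ uniformly in $k$. Under $m$, the right side of (4.7) tends to zero pointwise as $\delta\to0$, while the left side is at most $2$. We may therefore replace $\Psi$ by $\Psi_\delta$, let $k\to\infty$, and then let $\delta\to0$. This proves (4.6) for $m$. $\square$

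### 4.4. Existence and description of the limit

**Theorem 1.** *If the finite-gap sets $E_k$ satisfy (4.1), then $m_{E_k}$ converges to a shift-invariant probability measure $m_{\rho,A}$ on $\Omega$ that depends only on $\rho$ and $A$. This measure is characterized by the following properties.*

1. *Its kernel is $K(z,w)=(w-z)^{-1}+\int(z-x)^{-1}f_w(x)\,\rho(dx)$, where $f_w$ is the unique solution of (4.4).*
2. *The averages of products of the ratios $F(w)/F(z)$ are given by (3.1).*
3. *Given $F$, the continuous part of $\nu$ is shared equally by $\nu_+$ and $\nu_-$, and each atom of $\nu$ is assigned to one of them by an independent fair coin.*

*Proof.* By Lemmas 4, 5 and 6, limit points exist and each has these three properties. It remains to see that the properties determine the measure.

The Cauchy determinant in (3.1) is non-zero when all $2l$ points are distinct. Properties 1 and 2 therefore fix the average of $\prod_iF(w_i)/F(z_i)$ for such non-real points, and by continuity for all non-real points. The ratios are bounded by (2.3), and their complex conjugates are ratios of the same form. Their joint law is thus determined. Since

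$$F(w)=\lim_{t\to\infty}it\,\frac{F(w)}{F(it)},$$

the law of $F$ is determined, and with it the law of $(b_0,\nu)$. Property 3 then fixes the law of $(b_0,\nu_+,\nu_-)$, and this triple determines $J$. $\square$

**Remark 2.** Where $\gamma>0$, equation (4.4) has the form of the dressing equation of the thermodynamic Bethe ansatz [17], with occupation proportional to $\rho/\gamma$. Where $\gamma=0$, it reduces to the finite-gap equation (3.4). Theorem 1 allows both regimes to occur in different parts of the spectrum.

## 5. Equivalence of ensembles and relaxation

We now return to the periodic lattice, regarding periodic configurations as points of $\Omega$. A function on $\Omega$ is *local* if it depends on finitely many coordinates. We write $h_N=\frac1N\sum_{n=1}^Nh\circ S^n$.

### 5.1. Every torus reproduces the Gibbs ensemble

The following lemma is a standard application of the transfer operator (see [12, 16]). We include the argument in order to cover the observable $\log a_0$.

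**Lemma 7.** *The measures $\mathbf P_N$ of (1.3) converge to a shift-invariant probability measure $\mathbf G$. Let $h$ be $\log a_0$, a local polynomial, or a bounded continuous local function. Then $h_N\to\mathbf G(h)$ in mean square, both under $\mathbf P_N$ and under $\mathbf G$.*

*Proof.* Choose $c>0$ with $V(x)\ge cx^2-C$. By (2.2), applied at site $n$, the function

$$U_n=V(J)_{nn}-c(a_n^2+b_n^2)$$

is bounded below. It is a fixed function $U$ of $r+1$ consecutive pairs $\xi_j=(a_j,b_j)$, for some $r\ge1$. Let $\lambda$ be the probability measure proportional to $a^{2P-1}e^{-c(a^2+b^2)}da\,db$. Then $\mathbf P_N\propto e^{-\sum U_n}\lambda^{\otimes N}$. For $N\ge2r$ the normalizing constant is $\operatorname{tr}T^N$, where

$$(Tf)(\xi_1,\dots,\xi_r)=\int e^{-U(\xi_1,\dots,\xi_{r+1})}f(\xi_2,\dots,\xi_{r+1})\,\lambda(d\xi_{r+1})$$

is a bounded operator on $L^2(\lambda^{\otimes r})$.

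The operator $T^r$ has a bounded, strictly positive kernel. By Jentzsch's theorem it has a simple positive eigenvalue $\kappa^r$ that exceeds the rest of its spectrum in modulus. Since $T$ preserves positivity and commutes with $T^r$, the powers $\kappa^{-n}T^n$ converge to a rank-one projection. The convergence holds in trace norm because $T^{2r}$ is of trace class.

Each function $h$ in the statement is square integrable for the product of copies of $\lambda$. Insert $h$ into a block of consecutive factors $T$, and add $T^r$ on both sides. This gives an operator $T_h$ with bounded kernel, made of $d$ factors, say. For large $N$ and $d\le n\le N-d$,

$$\mathbf P_N(h)=\frac{\operatorname{tr}(T_hT^{N-d})}{\operatorname{tr}T^N},\qquad\mathbf P_N(h\cdot h\circ S^n)=\frac{\operatorname{tr}(T_hT^{n-d}T_hT^{N-n-d})}{\operatorname{tr}T^N}.$$

The first formula shows that each finite-dimensional marginal of $\mathbf P_N$ converges and has a uniformly bounded density with respect to the product measure. This defines $\mathbf G$, gives $\mathbf P_N(h)\to\mathbf G(h)$, and bounds $\mathbf P_N(h^2)$. The second formula shows that the covariance of $h$ and $h\circ S^n$ tends to zero as $n$ and $N-n$ tend to infinity. Both mean square statements follow. $\square$

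**Theorem 2.** *Let $\mathbf G$ be the generalized Gibbs ensemble with potential $V$ and pressure $P$. Put $\rho=\mathbf G(\sigma)$ and $\log A=\mathbf G(\log a_0)$. Then $\mathbf G=m_{\rho,A}$.*

*Consequently, let $\mathcal T_{E_k}$ be any sequence of Liouville tori of periodic Toda lattices, with periods $N_k$, that satisfies (4.1) for this pair $(\rho,A)$. Then $m_{E_k}\to\mathbf G$. Moreover, for every bounded continuous local function $h$,*

$$\int\big|h_{N_k}-\mathbf G(h)\big|\,dm_{E_k}\to0. \tag{5.1}$$

*Proof.* The Toda Poisson bracket is constant in the coordinates $(\log a_n,b_n)$, so the flows of the hierarchy preserve $\prod da_n\,db_n/a_n$. The remaining factors in (1.3) are conserved. Thus $\mathbf P_N$ is invariant under the hierarchy. Averaging over large boxes of flow times and using (F2) and (F4), we obtain

$$\mathbf P_N=\int m_{E(J)}\,\mathbf P_N(dJ), \tag{5.2}$$

where $E(J)$ is the spectrum of $J$.

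By Lemma 7, the empirical measure $\frac1N\sum_n\delta_{S^nJ}$ converges to $\mathbf G$ in $\mathbf P_N$-probability. By (F4) and the continuity of $\sigma$ on $\Omega_0$, it follows that $\rho_{E(J)}\to\rho$ in probability. Lemma 7 for $\log a_0$ and for $(J^4)_{00}$ shows that $A_{E(J)}\to A$ and that $\int x^4d\rho_{E(J)}$ has a finite limit, also in probability.

Realize the $\mathbf P_N$ on one probability space. Along a subsequence, (4.1) then holds almost surely. Theorem 1 and dominated convergence in (5.2) give $\mathbf G=m_{\rho,A}$. A second application of Theorem 1 gives $m_{E_k}\to\mathbf G$ for the prescribed tori.

For $N_k$-periodic $J$ and any $L$ we have $h_{N_k}=(h_L)_{N_k}$. By shift invariance, the left side of (5.1) is at most $\int|h_L-\mathbf G(h)|\,dm_{E_k}$. As $k\to\infty$ this tends to $\mathbf G(|h_L-\mathbf G(h)|)$, which is arbitrarily small for large $L$ by Lemma 7. $\square$

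**Remark 3.** For $V(x)=\beta x^2/2$, the measure $\mathbf G$ is a product measure with Gaussian $b_n$ and gamma distributed $a_n^2$. Theorem 2 says that this independence appears on each large torus with the thermal values of $\rho$ and $A$ and a bounded fourth moment, however its bands are arranged.

### 5.2. The state reached at long times

For the flow (1.1) itself we need one further result, due to Henrici and Kappeler [10]. On each level set of $\sum b_n$ and $\prod a_n$, the periodic lattice has global real-analytic Birkhoff coordinates. In these coordinates the Hamiltonian is a real-analytic function of the actions, with non-degenerate Hessian at the origin. Hence no non-trivial integer combination of the frequencies vanishes identically. The configurations with rationally dependent frequencies therefore form a Lebesgue null set.

**Theorem 3.** *Let $(a_n,b_n)_{n\in\mathbb Z}$ be a stationary ergodic sequence with absolutely continuous finite-dimensional distributions and*

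$$\mathbb E\big(a_0^4+b_0^4+|\log a_0|\big)<\infty.$$

*Put $\rho=\mathbb E\sigma$ and $\log A=\mathbb E\log a_0$. Let $J^{(N)}(t)$ be the $N$-periodic solution of (1.1) with initial values $(a_n,b_n)_{1\le n\le N}$. Then, almost surely, every bounded continuous function $h$ on $\Omega$ satisfies*

$$\lim_{N\to\infty}\ \lim_{t\to\infty}\frac1t\int_0^th\big(J^{(N)}(t')\big)\,dt'=\int h\,dm_{\rho,A}. \tag{5.3}$$

*Proof.* Let $E_N$ be the spectrum of $J^{(N)}(0)$. Almost surely, the frequencies are rationally independent for every $N\ge3$. The flow on $\mathcal T_{E_N}$ is then uniquely ergodic, so the inner limit equals $\int h\,dm_{E_N}$.

By the ergodic theorem, the empirical measure of the shifts of $J^{(N)}(0)$ converges almost surely to the law of the initial sequence. Indeed, periodization affects only a bounded number of terms in the average of a bounded local function. By (F4), $\rho_{E_N}\to\rho$ and $A_{E_N}\to A$. Finally,

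$$\int x^4\,d\rho_{E_N}\le\frac CN\sum_{n=1}^N(a_n^4+b_n^4),$$

which is almost surely bounded. So (4.1) holds, and Theorem 1 applies. $\square$

## 6. Discussion

We have shown that *the local statistics of a finite-gap torus are asymptotically determined by its density of states and its capacity*. Theorem 1 gives a rigorous meaning to the Toda soliton gas as a limit of finite-gap solutions with random phases. It also reduces the description of that gas to the linear equation (4.4). Theorem 2 shows that *the generalized Gibbs ensembles belong to this family*, which proves their equivalence with the uniform measures on individual tori. In particular, the determinant formula (3.1) holds in all these ensembles.

The order of the limits in Theorem 3 is essential for our argument: time tends to infinity before the volume does. We have not proved relaxation of the infinite lattice, and we give no rate. Nor have we shown that $m_{\rho,A}$ is a Gibbs measure when $(\rho,A)$ does not come from a polynomial potential.

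The fourth moment bound is used only in Lemma 4, and we do not know whether a second moment bound suffices. It would also be interesting to treat the Korteweg–de Vries equation. Its finite-gap tori have a density analogous to (2.8), but the unbounded band requires different estimates.
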